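\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fd{\mathfrak d}
\newcommand\ff{\mathfrak f}
\newcommand\fg{\mathfrak g}
\newcommand\fl{\mathfrak l}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ad}{ad}
\newcommand\proof{{\sl Proof. }}
\newcommand{\qed}{\hspace*{\fill}\hbox{$\Box$}\vspace{2ex}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{re}{Remark}[section]
\newtheorem{co}{Corollary}[section]
\newtheorem{lm}{Lemma}[section]
\begin{document}
\title{Holomorphic Riemannian Manifolds without Uniformisation}
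\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We ask whether a compact complex manifold with a holomorphic affine connection, or with a holomorphic Riemannian metric, can be modelled locally on some complex homogeneous space. This is known to be true for K\"ahler manifolds, for surfaces and, in the case of metrics, for threefolds. We show that it is false in every dimension $n\ge6$. Our manifolds carry a holomorphic Riemannian metric, but none of their finite coverings admits a flat holomorphic Cartan geometry of any type. We also construct such a manifold which fibres over a curve of genus greater than one.
\end{abstract}
\tableofcontents

\section{Introduction}

This paper deals with the uniformisation of compact complex manifolds which carry a holomorphic geometric structure. By a locally homogeneous structure on a complex manifold we mean a holomorphic atlas with values in a homogeneous space $G/H$ of a complex Lie group $G$ whose transition maps are locally given by elements of $G$. Equivalently, it is a flat holomorphic Cartan geometry. We call a compact connected complex manifold {\em uniformisable} if one of its finite unramified coverings admits a locally homogeneous structure. The model $G/H$ is arbitrary, and no completeness is required.

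All curves are uniformisable, whereas in higher dimension this property is rare. It is also rare that a compact complex manifold carries a holomorphic affine connection or a holomorphic Riemannian metric, i.e. a holomorphic field of non-degenerate symmetric bilinear forms. The uniformisation problem asks whether the existence of such a structure, which may be curved in an arbitrary way, forces the manifold to be uniformisable.

There is much evidence for a positive answer. M.~Inoue, S.~Kobayashi and T.~Ochiai proved in \cite{IKO} that a compact surface with a holomorphic affine connection admits a flat affine structure, and that a compact K\"ahler manifold with such a connection is covered by a torus. The latter conclusion holds for all holomorphic Cartan geometries on compact K\"ahler manifolds with $c_1=0$, see the account in \cite{BM}. Building on \cite{D07}, S.~Dumitrescu and A.~Zeghib showed in \cite{DZ} that a compact threefold with a holomorphic Riemannian metric has a finite covering which carries one of constant curvature. The classical non-K\"ahler examples, namely compact quotients of complex Lie groups and the deformations found by \'E.~Ghys \cite{Gh}, are uniformisable by construction. I.~Biswas, S.~Dumitrescu and B.~McKay observed in \cite{BDM} that every compact complex manifold then known to admit a holomorphic Cartan geometry also admitted a flat one.

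The problem should be distinguished from the question whether a {\em given} structure is locally homogeneous. Certain elliptic surfaces, for instance, carry inhomogeneous connections as well as flat ones \cite{D10}. So no computation of curvature can decide it. One has to show that the complex structure itself is incompatible with all models at once.

We will see that the answer is negative, even for metrics. For every $n\ge6$ there is a compact complex $n$-manifold which has a holomorphic Riemannian metric, hence a torsion-free holomorphic affine connection, and which is not uniformisable (Theorem \ref{T1}). Such a manifold necessarily also violates Conjecture 1.1 of \cite{BD}, which predicts that every holomorphic Riemannian metric on a compact manifold is locally homogeneous.

These examples are covered by $\CC^n$, so one might still hope that the universal covering is always a complex homogeneous space. This fails too. There is a compact holomorphic Riemannian manifold of dimension $66$ which fibres over a curve of genus greater than one and is covered by the product of a disc and $\CC^{65}$ (Theorem \ref{T2}). We do not claim that our dimensions are minimal. The uniformisation problem for connections in dimensions $3,4,5$ and for metrics in dimensions $4,5$ is not treated here.

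Our construction shares some linear algebra with the theory of metric Lie algebras. In \cite{KO} I.~Kath and M.~Olbrich study twofold extensions $\fl^*\oplus\fa\oplus\fl$, a construction which they attribute to L.~B\'erard Bergery. An extension of $\fl$ by $\fa$ need not have an invariant inner product, but it acquires one after a second extension by $\fl^*$. Correspondingly, a shear $\fl\to\fa$ becomes an isometry once it is completed by terms with values in $\fl^*$, and the completion is unique up to an antisymmetric map $\fl\to\fl^*$. In Section \ref{S2} we use these isometries to compensate translations by non-linear functions on $\fl$. This lets transcendental functions enter the deck transformations, and hence the complex structure, of a holomorphic Riemannian manifold.

In Section \ref{S3} we attach to a locally homogeneous structure a field of meromorphic functions. It is closed under differentiation, and it cannot contain the function field of a curve of positive genus. In Sections \ref{S4} and \ref{S5} we construct the compact manifolds and show that their deck transformations would force such a function field into it.

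\section{A construction of holomorphic metrics}\label{S2}

All vector spaces are complex and finite-dimensional unless stated otherwise. Products of 1-forms are symmetric products.

Let $\fl$ be a vector space and let $\fa$ be a vector space with a non-degenerate symmetric bilinear form. We equip $\fd=\fl^*\oplus\fa\oplus\fl$ with the inner product
$$\langle x,x\rangle=2p(q)+\langle A,A\rangle_\fa,\qquad x=(p,A,q).$$
For $\tau\in\Hom(\fl,\fa)$ with adjoint $\tau^*:\fa\to\fl^*$ and an antisymmetric map $\beta:\fl\to\fl^*$ we put
$$\Psi(\tau,\beta)=\begin{pmatrix}\Id&-\tau^*&\beta-\frac12\tau^*\tau\\0&\Id&\tau\\0&0&\Id\end{pmatrix}\in O(\fd).$$
For $\beta=0$ these are, up to the sign of $\tau$, the maps by which equivalences of twofold extensions are realised in \cite[Section 3]{KO}.

\begin{pr}\label{Pd}
Let $U$ be a complex manifold and $q:U\to\fl$ a local biholomorphism. Choose a vector space $\fb$ and a holomorphic map $N:U\to\Hom(\fd,\fb)$. Denote the points of
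$$M=U\times\fl^*\times\fa\times\fb\times\fb^*$$
by $(u,p,A,s,r)$ and put $x=(p,A,q(u)):M\to\fd$. Then
$$g=\langle dx,dx\rangle+2\,dr\,(ds-N\,dx)$$
is a holomorphic Riemannian metric on $M$.

Let $F$ be a biholomorphism of $M$ which covers a biholomorphism $F_0$ of $U$ and satisfies
$$x\circ F=\Psi x+x_0,\qquad s\circ F=Bs+\varphi(u),\qquad r\circ F=(B^{-1})^*r+r_0,$$
where $\Psi\in O(\fd)$, $B\in GL(\fb)$, $x_0$ and $r_0$ are constant, and $\varphi:U\to\fb$ is holomorphic. If
\begin{equation}\label{EK}
(N\circ F_0)\,\Psi\,dx-BN\,dx=d\varphi,
\end{equation}
then $F$ is an isometry.
\end{pr}

\begin{de}
We call $(M,g)$ the twofold extension of $U$ associated with $(\fa,\fb,N)$.
\end{de}

{\sl Proof of Proposition \ref{Pd}.} The components of $dx$, $ds-N\,dx$ and $dr$ form a holomorphic coframe, in which $g$ is constant and non-degenerate. By (\ref{EK}) we have
$$F^*(ds-N\,dx)=B\,ds+d\varphi-(N\circ F_0)\Psi\,dx=B(ds-N\,dx).$$
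Together with $F^*dx=\Psi\,dx$ and $F^*dr=(B^{-1})^*dr$ this gives $F^*g=g$.
\qed

\begin{re}{\rm
Constant translations of $p,A,s,r$ are always isometries. For $F_0=\Id$ and $B=\Id$, Equation (\ref{EK}) reads $N(\Psi-\Id)\,dx=d\varphi$. Thus a translation by a non-constant $\varphi$ can be made isometric by combining it with a map $\Psi(\tau,\beta)$. We will use $\beta$ for this purpose in Section \ref{S4} and $\tau$ in Section \ref{S5}. The metrics $g$ are relatives of the Riemann extensions of Patterson and Walker \cite{PW}.
}\end{re}

\section{An obstruction to uniformisation}\label{S3}

Let $X$ be a compact connected complex manifold with universal covering $\tilde X$.

\begin{de}
An admissible algebra for $X$ is a finite-dimensional complex Lie algebra of holomorphic vector fields on $\tilde X$ which spans the tangent space at some point and is invariant under a subgroup of finite index of the deck group.
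\end{de}

\begin{lm}\label{adm}
If $X$ is uniformisable, then it has an admissible algebra. The same is true if a finite covering of $X$ carries a holomorphic affine connection whose local Killing fields span the tangent space at some point.
\end{lm}
\proof In the first case we pull back the fundamental vector fields of $G$ by the developing map $\tilde X\to G/H$. In the second case we take the Lie algebra of all Killing fields on $\tilde X$. It is finite-dimensional, and it spans the tangent space at some point, since germs of Killing fields of an analytic connection on a simply connected manifold extend globally \cite[Chapter VI, \S6]{KN}.
\qed

The next proposition uses the map which sends a point to its isotropy algebra. This map is a standard tool in the theory of rigid transformation groups, see \cite{Gr}.

\begin{pr}\label{field}
Let $\fg$ be a finite-dimensional Lie algebra of holomorphic vector fields on a connected complex $n$-manifold $Z$ which spans the tangent space at some point. Let $\cF(\fg)$ be the field of meromorphic functions generated over $\CC$ by the quotients
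$$\frac{\eta_1\wedge\dots\wedge\eta_n}{\zeta_1\wedge\dots\wedge\zeta_n},\qquad \eta_j,\zeta_j\in\fg,\quad\zeta_1\wedge\dots\wedge\zeta_n\not\equiv0 .$$
\begin{enumerate}
\item If $\zeta_1,\dots,\zeta_k\in\fg$ are linearly independent at some point and $\sum\varphi_j\zeta_j\in\fg$ for meromorphic functions $\varphi_j$, then $\varphi_j\in\cF(\fg)$ for all $j$.
\item If $\varphi,q_1,\dots,q_k\in\cF(\fg)$, $dq_1\wedge\dots\wedge dq_k\not\equiv0$ and $d\varphi=\sum\varphi_j\,dq_j$, then $\varphi_j\in\cF(\fg)$ for all $j$.
\item $\cF(\fg)$ does not contain the function field of a curve of positive genus.
\end{enumerate}
\end{pr}
\proof For the first assertion we complete $\zeta_1,\dots,\zeta_k$ by elements of $\fg$ to a frame at a generic point and apply Cramer's rule.

If $\psi=\alpha/\alpha'$ is one of the generating quotients and $\zeta\in\fg$, then
$$\zeta(\psi)=(L_\zeta\alpha)/\alpha'-\psi\,(L_\zeta\alpha')/\alpha'\in\cF(\fg).$$
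Hence $\fg$ acts on $\cF(\fg)$ by derivations. In the situation of the second assertion choose $\zeta_1,\dots,\zeta_k\in\fg$ with $\det(\zeta_i(q_j))\not\equiv0$. Then the $\varphi_j$ form the unique solution of the system $\zeta_i(\varphi)=\sum_j\varphi_j\,\zeta_i(q_j)$, whose coefficients lie in $\cF(\fg)$.

Now let $Z_0\subset Z$ be the connected, open and dense set where $\fg$ spans the tangent space. Put $\kappa(z)=\{\zeta\in\fg\mid\zeta(z)=0\}$. This defines a holomorphic map from $Z_0$ to the Grassmannian of subspaces of codimension $n$ in $\fg$. Let $Y$ be the Zariski closure of its image. By the identity theorem $Y$ is irreducible, and it is also the Zariski closure of the image of any non-empty open subset of $Z_0$. The generators of $\cF(\fg)$ are quotients of linear forms in the Pl\"ucker coordinates of $\kappa$. Thus $\cF(\fg)\cong\CC(Y)$.

Fix $z\in Z_0$. For small $\zeta\in\fg$ the points $\exp(\zeta)z$ fill a neighbourhood of $z$, and $\kappa(\exp(\zeta)z)=e^{-\ad\zeta}\kappa(z)$. Therefore $Y$ is the closure of the orbit of $\kappa(z)$ under the Zariski closure of the group of inner automorphisms of $\fg$. This closure is a connected linear algebraic group, hence a unirational variety \cite[Theorem 18.2]{Bo}. So $Y$ is unirational. A curve dominated by $Y$ then receives a non-constant map from $\PP^1$ and has genus zero.
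\qed

If $\fg$ is admissible and $\fn$ is a finite-dimensional abelian Lie algebra of holomorphic vector fields with $[\fn,\fg]\subset\fg$, then Proposition \ref{field} applies to $\fg+\fn$. We will obtain $\fn$ from logarithms of deck transformations, using the following two lemmas.

\begin{lm}\label{LK}
If a solvable group acts linearly on a vector space, then it has a subgroup of finite index whose commutator subgroup acts unipotently.
\end{lm}
\proof By the Lie--Kolchin theorem the identity component of the Zariski closure of the image is triangular in a suitable basis.
\qed

\begin{lm}\label{poly}
Let $Q$ be a connected complex manifold and $V$ a vector space. Let $\Lambda$ be an additive group of holomorphic maps $Q\to V$ which is mapped isomorphically onto a cocompact lattice by evaluation at each point. We let $\mu\in\Lambda$ act on $Q\times V$ by $T_\mu(u,v)=(u,v+\mu(u))$, and we also regard $\mu$ as a vertical vector field.

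Let $\fg$ be a finite-dimensional $\Lambda$-invariant space of holomorphic vector fields on $Q\times V$ on which $\Lambda$ acts unipotently. Then the elements of $\fg$ are polynomial in $v$, and $[\mu,\fg]\subset\fg$ for all $\mu\in\Lambda$.
\end{lm}
\proof For $\eta\in\fg$ the element $T_\mu^*\eta\in\fg$ is a polynomial of degree less than $\dim\fg$ in $\mu$. Moreover,
$$\eta(u,v+\mu(u))=dT_\mu\big((T_\mu^*\eta)(u,v)\big),$$
and $dT_\mu$ is affine in $\mu$. Fix $u$ and let $v$ run through a compact fundamental domain. We see that $\eta(u,\cdot)$ has polynomial growth of order at most $\dim\fg$. By Liouville's theorem it is a polynomial of at most this degree.

We grade the vector fields which are polynomial in $v$ by giving $v$ the weight $1$, $\partial_v$ the weight $-1$, and functions and vector fields on $Q$ the weight $0$. All weights are at least $-1$, and $\ad\mu$ lowers them by one. Hence $\ad\mu$ is locally nilpotent and $T_\mu^*=\exp(\ad\mu)$. It follows that $\ad\mu=\log T_\mu^*$ preserves $\fg$.
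\qed

\section{The case of an elliptic base curve}\label{S4}

From now on $\fl=\CC^2$, equipped with the symplectic form $\omega(p,q)=p_1q_2-p_2q_1$, and $\lambda=2+\sqrt3$. In this section we write $q=(z,w)$ and put $\sigma=(\log\lambda)/2\pi i$. Consider the affine maps
\begin{align*}
a(z,w)&=(z+1,\,w),& b(z,w)&=(z+i,\,w+z+i/2),\\
c(z,w)&=(z,\,w+1),& d(z,w)&=(z,\,w+\sigma).
\end{align*}
We have $ba=cab$, and $c$ and $d$ commute with all four maps. Let $\Gamma_0=\langle a,b,c\rangle$ and $\Gamma=\Gamma_0\times\langle d\rangle$. The group $\Gamma$ acts on $z$ through the lattice $\ZZ[i]$, and the kernel of this action translates $w$ by the lattice $\ZZ+\sigma\ZZ$. Hence $\Gamma$ acts freely, properly and cocompactly. The quotient is a primary Kodaira surface.

The theta function $\theta(z)=\sum_{k\in\ZZ}e^{-\pi k^2+2\pi ikz}$ satisfies $\theta(z+1)=\theta(z)$ and $\theta(z+i)=e^{\pi-2\pi iz}\theta(z)$. For $f(z,w)=\theta(z)e^{2\pi iw}$ we obtain
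\begin{equation}\label{Ef}
f\circ\gamma=f\quad(\gamma\in\Gamma_0),\qquad f\circ d=\lambda f .
\end{equation}

We identify $\fl^*$ with $\fl$ by means of $\omega$. Then $\Id:\fl\to\fl^*$ is antisymmetric and $\Psi(0,\Id)(p,q)=(p+q,q)$. Take $U=\fl$, $\fa=0$, $\fb=\CC$ and $N\,dx=f_z\,dp_1+f_w\,dp_2$. The twofold extension is $\CC^6$ with the metric
\begin{equation}\label{Eg}
g=2\,(dp_1\,dw-dp_2\,dz)+2\,dr\,(ds-f_z\,dp_1-f_w\,dp_2).
\end{equation}
We lift each $\gamma\in\Gamma_0$, with linear part $\gamma'\in SL(2,\ZZ)$, and the map $d$ to $\CC^6$ by
\begin{align*}
\gamma(q,p,s,r)&=(\gamma q,\ \gamma'p,\ s,\ r),\\
\delta(q,p,s,r)&=\big(d(q),\ p+q,\ \lambda(s+f(q)),\ \lambda^{-1}r\big).
\end{align*}
Furthermore, let $\Lambda=\Lambda_1\times\Lambda_2$ act by translations of $p$ and of $(s,r)$, where
$$\Lambda_1=(\tfrac12\ZZ[i])^2,\qquad\Lambda_2=\{(\alpha+\alpha'\sqrt3,\ \alpha-\alpha'\sqrt3)\mid\alpha,\alpha'\in\ZZ[i]\}.$$
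Let $\Pi$ be the group generated by $\Gamma_0$, $\delta$ and $\Lambda$.

\begin{pr}\label{P6}
The group $\Pi$ is solvable and acts freely, properly and cocompactly by isometries of {\rm(\ref{Eg})}.
\end{pr}
\proof By (\ref{Ef}), Equation (\ref{EK}) holds for $\gamma\in\Gamma_0$ with $\Psi=\gamma'\oplus\gamma'$, $B=1$ and $\varphi=0$. For $\delta$ we have $\Psi=\Psi(0,\Id)$, $B=\lambda$ and $\varphi=\lambda f$. The left hand side of (\ref{EK}) is then
$$\lambda f_z\,(dp_1+dz)+\lambda f_w\,(dp_2+dw)-\lambda(f_z\,dp_1+f_w\,dp_2)=\lambda\,df.$$
Thus $\Pi$ consists of isometries.

The lattice $\Lambda\subset\CC^4$ is normalised by $\Gamma_0$ and $\delta$. For $\gamma\in\{a,b,c\}$ the maps $\delta\gamma$ and $\gamma\delta$ differ by the translation of $p$ by $\gamma(0)\in\Lambda_1$. Hence $\Pi/\Lambda\cong\Gamma$. This group acts on $\CC^2\times(\CC^4/\Lambda)$ and covers the action of $\Gamma$ on $\CC^2$, which gives the remaining assertions.
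\qed

\begin{theo}\label{T1}
Let $X_6=\Pi\backslash\CC^6$ and let $Y$ be any compact connected complex manifold, possibly a point. Then $X_6\times Y$ has no admissible algebra.

In particular, for every $n\ge6$ there is a compact complex manifold of dimension $n$ which carries a holomorphic Riemannian metric and is not uniformisable.
\end{theo}

The proof rests on the following lemma, in which the points of $\tilde Y$ are merely parameters. We put
$$\Xi=z\,\partial_{p_1}+w\,\partial_{p_2}+f\,\partial_s .$$

\begin{lm}\label{norm}
Let $\fg$ be a finite-dimensional space of holomorphic vector fields on $\CC^6\times\tilde Y$ which is invariant under a subgroup of finite index of $\Pi$. Then $\fg$ is normalised by $\partial_{p_1}$, $\partial_{p_2}$, $\partial_s$ and $\Xi$.
\end{lm}
\proof By Lemma \ref{LK} there is a subgroup $\Pi_0\subset\Pi$ of finite index which preserves $\fg$ and whose commutator subgroup $\Pi_0'$ acts unipotently. Choose $j\ge1$ such that $\Pi_0$ contains all $j$-th powers. Then $\Pi_0'$ contains
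\begin{itemize}
\item the commutator of $a^j$ and $b^j$, which equals $c^{\pm j^2}$,
\item the commutators of $\delta^j$ with $j\Lambda_2$, which have finite index in $\Lambda_2$,
\item the commutators of $b^j$ with $j\Lambda_1$, which have finite index in $\Lambda_1\cap\{p_1=0\}$,
\item the commutators of $\delta^j$ with $a^j$ and with $b^j$, which are elements of $\Lambda$ with $p_1$-components $\pm j^2$ and $\pm ij^2$.
\end{itemize}
Consequently, there is a $k\ge1$ such that $k\Lambda$, $c^k$ and $\delta^k$ preserve $\fg$, and $k\Lambda$ and $c^k$ act unipotently. By Lemma \ref{poly} the elements of $\fg$ are polynomial in $(p,s,r)$, and $\fg$ is normalised by $\partial_{p_1},\partial_{p_2},\partial_s$.

To deal with $\Xi$ we replace $s$ and $r$ by the coordinates $s'=se^{-2\pi iw}$ and $r'=re^{2\pi iw}$. The elements of $\fg$ are still polynomial in $v=(p,s',r')$. In the new coordinates $\Xi=z\partial_{p_1}+w\partial_{p_2}+\theta(z)\partial_{s'}$ and
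$$\delta(z,w,p,s',r')=(z,\ w+\sigma,\ p+q,\ s'+\theta(z),\ r').$$
Thus $c$ and $\delta$ are the time-one maps of the vector fields
\begin{equation}\label{Elog}
\partial_w\qquad\mbox{and}\qquad\sigma\partial_w+\Xi-\tfrac\sigma2\,\partial_{p_2}.
\end{equation}
Let $\mathcal P$ be the space of holomorphic vector fields which are polynomial in $(w,v)$. Give $w$ the weight $1$, $v$ the weight $2$, and $z$ and the parameters the weight $0$. Bracketing with either field in (\ref{Elog}) strictly lowers weights. Hence $c^*$ and $\delta^*$ act locally unipotently on $\mathcal P$, and their logarithms are the brackets with these fields.

Since $c^k$ acts unipotently on $\fg$, each $\eta\in\fg$ is in a unique way a polynomial in $w$ whose coefficients are $k$-periodic in $w$. Expanding the coefficients into Fourier series we obtain
$$\eta=\sum_{m\in\ZZ}e^{2\pi imw/k}\,P_m(\eta)$$
with uniquely determined $P_m(\eta)\in\mathcal P$ of bounded degree. Uniqueness and $e^{2\pi i\sigma}=\lambda$ give
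$$P_m\circ(c^k)^*=(c^k)^*\circ P_m,\qquad P_m\circ(\delta^k)^*=\lambda^m\,(\delta^k)^*\circ P_m .$$
As $(\delta^k)^*$ is locally unipotent on $\mathcal P$, the map $P_m$ vanishes on all generalised eigenspaces of $(\delta^k)^*$ in $\fg$ except the one for the eigenvalue $\lambda^m$. The numbers $\lambda^m$ are pairwise distinct. Therefore
$$\fg=\bigoplus_m e^{2\pi imw/k}\,P_m(\fg),$$
with finitely many non-zero summands. Each $P_m(\fg)\subset\mathcal P$ is invariant under $c^k$ and $\delta^k$. So it is normalised by both fields (\ref{Elog}), and hence by $\Xi-\frac\sigma2\partial_{p_2}$. The latter field annihilates $w$, so it normalises $\fg$. Since $\partial_{p_2}$ normalises $\fg$, the same is true for $\Xi$.
\qed

{\sl Proof of Theorem \ref{T1}.} Assume that $\fg$ is admissible for $X_6\times Y$. The fields $\partial_{p_1},\partial_{p_2},\partial_s,\Xi$ span an abelian Lie algebra $\fn$, and $\fg+\fn$ is a Lie algebra by Lemma \ref{norm}. We apply Proposition \ref{field} to $\cF=\cF(\fg+\fn)$. By its first assertion $z,w,f\in\cF$. By the second one $\cF$ contains
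$$\partial_z(f_z/f)=(\log\theta)''={\rm const}-\wp\big(z-\tfrac{1+i}2\big)$$
and the derivative of this function. Here $\wp$ is the Weierstrass function of $\ZZ[i]$. Hence $\cF$ contains the function field of the elliptic curve $\CC/\ZZ[i]$, which contradicts the third assertion.

The last statement follows from Proposition \ref{P6} and Lemma \ref{adm} if we take for $Y$ a torus of dimension $n-6$ with a flat holomorphic metric.
\qed

In view of Lemma \ref{adm} we have also proved

\begin{co}
No finite covering of $X_6\times Y$ admits a flat holomorphic Cartan geometry, whatever the model. No holomorphic affine connection on such a covering is locally homogeneous on any non-empty open set.
\end{co}

\begin{re}{\rm
If we replace $f$ by $\varepsilon f$ throughout, we obtain a holomorphic family of compact holomorphic Riemannian manifolds. The member with $\varepsilon=0$ is flat, and the above proof applies to all other members. Thus uniformisability can be lost under an arbitrarily small deformation of a flat holomorphic Riemannian manifold.
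}\end{re}

\section{Holomorphic metrics over a curve of higher genus}\label{S5}

A connected homogeneous space of a complex Lie group has no non-constant bounded holomorphic functions. So a manifold covered by such a space cannot fibre over a curve of genus greater than one. The aim of this section is the following theorem.

\begin{theo}\label{T2}
There is a compact complex manifold $X$ of dimension $66$ with a holomorphic Riemannian metric such that
\begin{enumerate}
\item $X$ admits a holomorphic submersion onto a curve of genus at least $5$,
\item $\tilde X$ is the product of a disc and $\CC^{65}$,
\item $X$ has no admissible algebra, so it is not uniformisable.
\end{enumerate}
\end{theo}

The canonical bundle of the base curve has to be cancelled by a variation of the fibres. We achieve this by a quaternionic family of tori, an idea which goes back to Blanchard, Calabi and Sommese \cite{Bl,Ca,So}. The twofold extension will turn the varying periods of this family into isometries. As a base we use the affine cone over a projective structure on a curve, compare \cite{Kl}.

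\begin{lm}\label{curve}
There exist a compact curve $C=\Sigma\backslash\tilde C$ with universal covering $\tilde C$, a holomorphic principal $\CC^*$-bundle $U\to\tilde C$ with a commuting lift of the action of $\Sigma$, a homomorphism $h:\Sigma\to SL(2,\ZZ)$ and holomorphic maps $q,e:U\to\CC^2\setminus\{0\}$ such that, for $\gamma\in\Sigma$ and $t\in\CC^*$,
\begin{itemize}
\item[(i)] $q$ is a local biholomorphism, $q(\gamma u)=h(\gamma)q(u)$ and $q(tu)=t^2q(u)$,
\item[(ii)] $e(\gamma u)=e(u)$ and $e(tu)=t^{-1}e(u)$,
\item[(iii)] the induced map $[e]:C\to\PP^1$ is an unramified covering $C\to C_0$ followed by a double covering $C_0\to\PP^1$ with twelve branch points.
\end{itemize}
\end{lm}
\proof The involutions $z\mapsto3j-1/(z-3j)$, $j=1,\dots,6$, lie in $PSL(2,\ZZ)$. Each of them interchanges the interior and the exterior of one of the disjoint discs $|z-3j|\le1$. By Klein's combination theorem (see \cite{Ma}) they generate a free product, and the common exterior of the discs is a fundamental domain for its domain of discontinuity $\Omega\subset\PP^1$. The quotient is a sphere with twelve cone points of order two. The words of even length form a free group $S$, which we lift to $SL(2,\ZZ)$. The quotient $C_0=S\backslash\Omega$ is a hyperelliptic curve of genus $5$.

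The tautological bundle of $\PP^1$ induces a line bundle $L$ on $C_0$ with $L^2\cong K_{C_0}$. The complement of its zero section is $S\backslash D$, where $D\subset\CC^2\setminus\{0\}$ is the cone over $\Omega$. The hyperelliptic line bundle $R$ satisfies $R^4\cong K_{C_0}$. Hence $L\cong R^2$ on a connected unramified covering $C\to C_0$ of degree at most two.

Let $U$ be the complement of the zero section in the pull back of $R$ to $\tilde C$. The squaring map $R\to L$ yields a map $q:U\to D$ with Property (i). A section of $R$ has the form $e_j(u)\,u$ for a function $e_j$ with Property (ii). A basis of the hyperelliptic pencil now gives $e=(e_1,e_2)$.
\qed

We put
$$\ff=\fl\oplus\fl,\qquad\fm=\ff\otimes\fl,\qquad\fb=\ff\otimes\CC^2 .$$
The group $\Sigma$ acts on $\fl$ by $h$ and trivially on the factor $\CC^2$ of $\fb$. So it acts on all these spaces and their duals, by integral matrices with respect to the standard bases. We let $t\in\CC^*$ act on
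\begin{equation}\label{Ew}
\fl,\ \fl^*,\ \ff,\ \fm,\ \fm^*,\ \fb,\ \fb^*\qquad\mbox{by}\qquad t^2,\ t^{-2},\ t,\ t^3,\ t^{-3},\ 1,\ 1 .
\end{equation}
Let $\fa=\fm\oplus\fm^*$ with $\langle m+y,m+y\rangle_\fa=2y(m)$. Define $J:U\to\Hom(\fl,\CC^2)$ by $de=J\,dq$ and put $N\,dx=(\Id_\ff\otimes J)\,dm$. The twofold extension $M$ associated with $(\fa,\fb,N)$ has dimension $36$, and its metric is
$$g=2\,dp\,(dq)+2\,dy\,(dm)+2\,dr\,\big(ds-(\Id_\ff\otimes J)\,dm\big).$$

For $y\in\fm^*$ and $\xi\in\ff$ we write $y\xi=y(\xi\otimes\cdot\,)\in\fl^*$. Let $\cH$ be the space $\ff\times\fl^*\times\fm\times\fm^*$ with the group law
$$(\xi,p,m,y)(\xi',p',m',y')=(\xi+\xi',\ p+p'-y'\xi,\ m+m',\ y+y').$$
It is a nilpotent complex Lie group of dimension $22$. An element $(\xi,p_0,m_0,y_0)$ acts on $M$ by fixing $u$ and $r$ and sending $(p,m,y,s)$ to
\begin{equation}\label{Eact}
\big(p+p_0-y\xi,\ \ m+m_0+\xi\otimes q(u),\ \ y+y_0,\ \ s+\xi\otimes e(u)\big).
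\end{equation}

The formula $\jmath(v_1,v_2)=(-\bar v_2,\bar v_1)$ defines antilinear maps of square $-1$ on $\ff=\fl\oplus\fl$ and on $\CC^2$. Let $W\subset\fb$ be the fixed space of the antilinear involution $\jmath\otimes\jmath$. It is a $\Sigma$-invariant real form of $\fb$. We let $W$ and $\fb^*$ act on $M$ by translations of $s$ and $r$.

\begin{pr}\label{PM}
The real Lie group $\cH\times W\times\fb^*$ acts on $M$ by holomorphic isometries, simply transitively on each fibre of $M\to U$. The group $\Sigma\times\CC^*$ acts on $M$ by holomorphic isometries as well. It normalises $\cH\times W\times\fb^*$ and acts on it by the linear maps given by $h$ and {\rm(\ref{Ew})}.
\end{pr}
\proof In (\ref{Eact}) we have $\Psi=\Psi(\tau,0)$ with $\tau=\xi\otimes\cdot\,$, and $\varphi=\xi\otimes e$. Equation (\ref{EK}) holds because
$$N(\Psi-\Id)\,dx=\xi\otimes J\,dq=d\varphi .$$
For $\Sigma\times\CC^*$ it holds with $\varphi=0$, since $J(\gamma u)=J(u)h(\gamma)^{-1}$ and $J(tu)=t^{-3}J(u)$. The last assertion is read off from (\ref{Eact}) and Lemma \ref{curve}.

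The vectors $e(u)$ and $\jmath e(u)$ are linearly independent. Hence $\xi\otimes e(u)\in W$ implies $\xi=0$. Counting real dimensions we get
\begin{equation}\label{Esum}
\fb=(\ff\otimes e(u))\oplus W\qquad\mbox{for all }u\in U .
\end{equation}
Together with (\ref{Eact}) this proves simple transitivity.
\qed

We need a lattice which is normalised by $\lambda\in\CC^*$. As in the construction of Anosov automorphisms of nilmanifolds in \cite{Sm}, we obtain it by adding a Galois conjugate copy of $\cH$. This copy has to carry a metric, too. For this purpose we add directions whose lattice comes from a cubic field, in the manner of \cite{OT}.

Let $T=\{v\in(\CC^*)^3\mid v_1v_2v_3=1\}$ and $M'=\cH\times\fl^3\times T$. This manifold has dimension $30$. We denote its points by $(\xi',p',m',y';z_1,z_2,z_3;v)$, where $\xi'=(\xi_1',\xi_2')$. The forms $d\xi'$, $dp'+dy'\,\xi'$, $dm'$, $dy'$ constitute a left-invariant coframe of $\cH$. Thus
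$$g'=\frac{(dp'+dy'\,\xi')(dz_1)}{v_1}+\frac{\omega(d\xi_1',dz_2)}{v_2}+\frac{\omega(d\xi_2',dz_3)}{v_3}+dy'(dm')+\sum_{j=1}^3\Big(\frac{dv_j}{v_j}\Big)^2$$
is a holomorphic Riemannian metric on $M'$. It is invariant under left translations of $\cH$ and under translations of $\fl^3$.

\medskip
{\sl Proof of Theorem \ref{T2}.} We first construct $X$. By Proposition \ref{PM} the real Lie group
$$G=\cH\times\cH\times W\times\fb^*\times\fl^3$$
acts on $(M\times M',g\oplus g')$ by holomorphic isometries, simply transitively on the fibres over $U\times T$. Let $\cO=\ZZ[i,\sqrt3]$ and let $\alpha\mapsto\hat\alpha$ be the automorphism which fixes $i$ and changes the sign of $\sqrt3$. Choose a totally real cubic field with ring of integers $\cO_3$, which we embed into $\mathbb R^3$. Let $\Delta\subset G$ be the product of the following cocompact lattices:
\begin{itemize}
\item $\{(n,\hat n)\mid n\in\cH\mbox{ has coordinates in }\cO\}\subset\cH\times\cH$,
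\item the groups $\Lambda_W\subset W$ and $\Lambda_{\fb^*}\subset\fb^*$ of points with coordinates in $\ZZ[i]$,
\item $\ZZ[i]^2\otimes\cO_3\subset\fl^3$.
\end{itemize}

Three further groups act on $M\times M'$. The group $\Sigma$ acts on $M$, on $\cH$ and on $\fl^3$ as above, and trivially on $T$. The group $E$ of totally positive units of $\cO_3$ acts by $z_j\mapsto\epsilon_jz_j$, $v_j\mapsto\epsilon_jv_j$, and trivially on the other factors. Finally, let $\delta$ act on $M$ as $\lambda\in\CC^*$, on the factor $\cH$ of $M'$ as $\lambda^{-1}\in\CC^*$, trivially on $\fl^3$, and on $T$ by multiplication by $(\lambda^2,\lambda^{-1},\lambda^{-1})$.

These three actions commute and preserve $g\oplus g'$. For $\delta$ this holds because it multiplies $dp'+dy'\,\xi'$, $d\xi'$, $dm'$, $dy'$ by $\lambda^2$, $\lambda^{-1}$, $\lambda^{-3}$, $\lambda^3$, respectively. They also normalise $\Delta$, where for $\delta$ we use $\hat\lambda=\lambda^{-1}$.

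By Dirichlet's unit theorem $E$ is a cocompact lattice in $T$. Furthermore, $\Sigma\times\langle\delta\rangle$ acts freely, properly and cocompactly on $U$. Hence $\Sigma\times\langle\delta\rangle\times E$ acts in the same way on $U\times T$, and
$$X=\big(\Delta\rtimes(\Sigma\times\langle\delta\rangle\times E)\big)\backslash(M\times M')$$
is a compact holomorphic Riemannian manifold of dimension $66$. The projection to $\tilde C$ induces a holomorphic submersion $X\to C$. Since $\tilde C$ is a disc and $U\cong\tilde C\times\CC^*$, the first two assertions follow.

\medskip
Now assume that $\fg$ is admissible for $X$. The group $\Delta\rtimes\langle\delta\rangle$ lifts to a subgroup of the deck group. Let $\Lambda_0\subset\Delta$ consist of the pairs $(n,\hat n)$ with $n=(\xi,p_0,m_0,0)$, and put $\Lambda=\Lambda_0\times\Lambda_W$. Write $\tilde X=Q\times V$, where $V$ is the space of the coordinates $(p,m,s,\xi',p',m')$ and $Q$ is the space of the remaining ones. By (\ref{Eact}) and (\ref{Esum}) the group $\Lambda$ acts by translations as in Lemma \ref{poly}. At a point of $Q$ over $u\in U$ the real span of $\Lambda_0$ is the complex subspace
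$$V_u=\{(p,m,s,\xi',p',m')\in V\mid s\in\ff\otimes e(u)\}.$$

Conjugation by $\delta$ multiplies $\xi,p_0,m_0$ by $\lambda,\lambda^{-2},\lambda^3$. Therefore Lemma \ref{LK}, applied to a subgroup of finite index of $\Lambda_0\rtimes\langle\delta\rangle$, yields a $k\ge1$ such that $k\Lambda$ preserves $\fg$ and $k\Lambda_0$ acts unipotently. We claim that all of $k\Lambda$ acts unipotently.

Let $\eta\in\fg$ be a common eigenvector of $k\Lambda$ with character $\chi$. Take a non-zero component $\psi$ of $\eta$ in the direction of $Q$ or, if there is none, in the direction of $V$. Then $\psi\circ T_\mu=\chi(\mu)\psi$ for $\mu\in k\Lambda$. Over a small open subset of $Q$ the function $\psi$ is thus a non-zero holomorphic section of a flat line bundle on each torus $V/k\Lambda$. Such a section has no zeros, since the bundle has degree zero. Its logarithmic derivative along $V$ is a holomorphic 1-form on the torus, hence a linear form $\ell\in V^*$. It depends holomorphically on the point of $Q$ and satisfies $\exp\ell(\mu)=\chi(\mu)$.

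Since $\chi$ is trivial on $k\Lambda_0$, the form $\ell$ takes purely imaginary values on $V_u$. So it vanishes on $V_u$, and in particular it depends only on $s$. Its values on $k\Lambda_W$ are locally constant on $Q$, and $\Lambda_W$ spans $\fb$ over $\CC$. Hence $\ell$ is locally constant and vanishes on $\ff\otimes e(u)$ for all $u$ in an open set. As $[e]$ is not constant, these subspaces span $\fb$. Thus $\ell=0$ and $\chi=1$, which proves the claim.

By Lemma \ref{poly} the complex span $\fn$ of the vector fields $\mu\in\Lambda$ normalises $\fg$. It is abelian and contains the constant fields in the directions of $p$, $m$ and $s$. For each $\xi\in\ff$ it also contains the field whose components in these directions are $-y\xi$, $\xi\otimes q$ and $\xi\otimes e$, and whose other components vanish. By Proposition \ref{field} the field $\cF=\cF(\fg+\fn)$ contains $q_1,q_2,e_1,e_2$, and therefore also $\det J$.

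The function $\det J$ is $\Sigma$-invariant and homogeneous of degree $-6$. By Lemma \ref{curve} it vanishes exactly over the ramification points of $[e]$, and it does so to first order. Let $P$ be a binary form of degree $12$ whose roots are the twelve branch points. Then $(\det J)^2/P(e_1,e_2)$ descends to a function on $C$ without zeros and poles, so it is a non-zero constant. Consequently,
$$\big(\det J/e_2^6\big)^2={\rm const}\cdot P(e_1/e_2,1).$$
Thus $\cF$ contains the function field of the curve $C_0$ of genus $5$. This contradicts Proposition \ref{field}.
\qed

\begin{co}
There is a compact complex manifold which admits a holomorphic Riemannian metric but no geodesically complete holomorphic affine connection.
\end{co}
\proof Every holomorphic map $\CC\to X$ takes values in a fibre of $X\to C$. So a geodesic which is transversal to a fibre cannot be defined on all of $\CC$.
\qed

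\end{document}
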